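\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{fact}[equation]{Fact}
\newtheorem*{mainthm}{Theorem~\ref{Thm:Main}}
\newtheorem*{maincor}{Corollary~\ref{Cor:Bound}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}

\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bdy}{\partial}
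\newcommand{\from}{\colon}
\newcommand{\asydim}{\operatorname{\mathsf{dim}_{\mathsf{asym}}}}

\begin{document}

\title{The boundary of the disk graph is a N\"obeling space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Gromov boundary of the disk graph of a genus $g$ handlebody is the N\"obeling space of dimension $2g-4$. Thus the disk graph has asymptotic dimension at least $2g-3$, and its quasi-isometry type determines the genus.
\end{abstract}

\maketitle

\section{Introduction}

The disk graph $\calD(V)$ of a handlebody $V$ records which essential disks in $V$ can be made disjoint. Masur and Schleimer proved that it is Gromov hyperbolic~\cite[Section~20]{MS}. Hamenst\"adt~\cite{Ham2}, and Fujiwara and Schleimer~\cite{FS}, bounded its asymptotic dimension by a quadratic function of the genus. The latter authors ask how tight their bound is.

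For a hyperbolic graph, the natural source of lower bounds is the topology of the Gromov boundary. Hamenst\"adt has identified $\bdy\calD(V)$ with a space of laminations~\cite[Theorem~5]{Ham1}. As far as we know, its dimension has not been determined. The model for an answer is the curve graph of a punctured sphere. Hensel and Przytycki~\cite{HP} (for five punctures) and Gabai~\cite{Gabai} (in general) proved that its boundary is a N\"obeling space. Recall that the $n$--dimensional \emph{N\"obeling space} is the set of points of $\RR^{2n+1}$ with at most $n$ rational coordinates.

Here we find the boundary of the disk graph in every genus.

\begin{mainthm}
Suppose that $V$ is a handlebody of genus $g \geq 2$. Then $\bdy\calD(V)$ is homeomorphic to the N\"obeling space of dimension $2g-4$.
\end{mainthm}

\noindent
In particular the boundary has dimension exactly $2g-4$, and is $(2g-5)$--connected and locally $(2g-5)$--connected. We deduce the following.

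\begin{maincor}
Suppose that $V$ is a handlebody of genus $g\geq 2$. Then
\[
\asydim \calD(V) \geq 2g-3.
\]
Also, handlebodies of different genera, both at least two, have disk graphs that are not quasi-isometric.
\end{maincor}

The arguments of~\cite{HP,Gabai} use general position in the sphere of projective measured laminations. There is no such manifold available for disks. We work instead in the complex $\calK$ of disk systems that cut $V$ into balls, the analogue of Hatcher's complex of simple sphere systems~\cite{Hatcher}. It has dimension $2g-3$. The main step, Proposition~\ref{Prop:Push}, pushes any $(2g-4)$--dimensional polyhedron in $\calK$ one unit further from a given finite set of disks, moving points only a bounded distance.

Several ideas are borrowed. Wright~\cite{Wright} builds paths in the boundary of the curve graph by working outwards one sphere at a time; see also Cao and Prakash~\cite{CP}. Our Morse function is adapted from the proof by McEwen and Zaremsky~\cite{MZ} of the degree theorem of Hatcher and Vogtmann~\cite{HV}. To control its descending links we use Gabai's theorem for planar surfaces. The upper bound on dimension follows an idea of Bestvina and Mess~\cite{BM}, and uses the finiteness of asymptotic dimension from~\cite{FS,Ham2}.

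We do not prove a matching upper bound for the asymptotic dimension. Our maps into $\calK$ are continuous but need not be uniformly Lipschitz; compare Webb's failure of isoperimetric inequalities for disk complexes~\cite{Webb}. So the following remains.

\begin{question}
Is $\asydim \calD(V)$ equal to $2g-3$?
\end{question}

\section{Background}

Throughout, $V$ is a handlebody of genus $g \geq 2$ and $S = \bdy V$. We set
\[
n = 2g-4.
\]
The letter $C$ denotes a positive constant depending only on $g$. Its value may change from one appearance to the next.

A space is $(-1)$--connected if it is non-empty. Every space is $q$--connected for $q \leq -2$. The join of an $(a-2)$--connected complex and a $(b-2)$--connected complex is $(a+b-2)$--connected. We do not distinguish between a poset and its order complex.

\subsection{Hyperbolic graphs}

Suppose that $X$ is the disk graph, or the curve graph of a subsurface of $S$. Fix a base vertex $o$. We write $(x|y)_z$ for the Gromov product. We give $\bdy X$ a visual metric $\varrho$, so $\varrho(y,y')$ is comparable to $e^{-\epsilon (y|y')_o}$. This metric is complete~\cite{BS}. It is separable because $X$ is countable.

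For $y \in X \cup \bdy X$ and $t \geq 0$, let $\gamma_t(y)$ be a vertex at distance $\lfloor t \rfloor$ from $o$ on a geodesic, or uniform quasi-geodesic ray, from $o$ to $y$. If $y \in X$ and $t > d(o,y)$ we take $\gamma_t(y) = y$. If $(y|y')_o \geq t$ then $d(\gamma_t(y),\gamma_t(y')) \leq C$.

A function from a space to $X$ is \emph{$r$--continuous} if every point has a neighbourhood whose image has diameter at most $r$. For example, $(y,t) \mapsto \gamma_t(y)$ is $C$--continuous on $\bdy X \times [0,\infty)$.

We will use complexes $\calZ$ whose vertices are vertices, or cliques, of $X$. Their simplices have diameter at most $C$ in $X$, and every vertex of $X$ is within $C$ of one of them. We always measure distances between points of $\calZ$ in $X$, using any vertex of a simplex containing the point. We call $\calZ$ \emph{uniformly $q$--connected} if for every $r$ there is an $r'$ with the following property: for $k \leq q$, every map $S^k \to \calZ$ with image of diameter at most $r$ extends to a map of $B^{k+1}$ with image of diameter at most $r'$.

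\begin{lemma}
\label{Lem:Extend}
Suppose that $\calZ$ is uniformly $(q-1)$--connected. For every $r$ there is an $r'$ with the following property. Suppose that $(Y,Y_0)$ is a compact polyhedral pair of dimension at most $q$, that $\phi \from Y \to X$ is $r$--continuous, and that $f \from Y_0 \to \calZ$ is continuous and within $r$ of $\phi$. Then $f$ extends to a continuous map $Y \to \calZ$ within $r'$ of $\phi$.
\end{lemma}

\begin{proof}
Triangulate $Y$ so that $\phi$ sends each simplex to a set of diameter at most $r$. Send each vertex outside $Y_0$ to a point near its image under $\phi$. Now extend over one skeleton at a time.
\end{proof}

\begin{lemma}
\label{Lem:Limit}
Suppose that $z$ is a vertex of $X$ and that $f_j \from Y \to X$, for $j \geq 0$, are $C$--continuous. Suppose that $d(f_j(u),f_{j+1}(u)) \leq C$ and $d(z,f_j(u)) \geq j-2$ for all $j$ and $u$. Then the $f_j$ converge pointwise to a continuous map $f \from Y \to \bdy X$, and
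\[
(f_j(u)|f(u))_z \geq \frac{j}{2} + \frac{d(z,f_0(u))}{C} - C.
\]
\end{lemma}

\begin{proof}
Put $D = d(z,f_0(u))$. Then $d(z,f_j(u))$ is at least both $j-2$ and $D - Cj$. So it is at least $j/2 + D/C - C$. The same bound holds for $(f_j(u)|f_{j+1}(u))_z$. Summing a geometric series in the visual metric based at $z$ gives convergence and the inequality. For each $j$, all $u'$ near $u$ satisfy $(f(u)|f(u'))_z \geq j/2 - C$. Thus $f$ is continuous.
\end{proof}

\subsection{Dimension and N\"obeling spaces}

A metric space has \emph{asymptotic dimension} at most $q$ if, for every $R$, it has a cover by uniformly bounded sets so that each $R$--ball meets at most $q+1$ of them. We write $\dim$ for covering dimension.

\begin{fact}[\cite{Morita}]
\label{Fac:Morita}
If $Z$ is a non-empty metric space then $\dim (Z \times [0,1]) = \dim Z + 1$.
\end{fact}

A space $Z$ has the \emph{locally finite $n$--disks property} if the following holds. For every open cover of $Z$ and every sequence of maps $h_i \from B^n \to Z$ there are maps $h_i' \from B^n \to Z$ so that
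\begin{itemize}
\item for all $i$ and $u$, some member of the cover contains both $h_i(u)$ and $h'_i(u)$, and
\item every point of $Z$ has a neighbourhood meeting only finitely many of the images $h_i'(B^n)$.
\end{itemize}
We use the characterisation of N\"obeling spaces~\cite{Levin,Nagorko} in the form given in~\cite[Section~2]{HP}.

\begin{fact}
\label{Fac:Nobeling}
Suppose that $Z$ is a non-empty, complete, separable metric space. Suppose that $Z$ is $(n-1)$--connected, is locally $k$--connected for all $k < n$, and has the locally finite $n$--disks property. Then $Z$ is strongly universal in dimension $n$; in particular it contains an $n$--cube. If also $\dim Z \leq n$, then $Z$ is homeomorphic to the $n$--dimensional N\"obeling space.
\end{fact}

\subsection{Curves and subsurfaces}

Curves are simple, closed, essential, and considered up to isotopy. A curve \emph{in} a subsurface is required to be non-peripheral there. Two curves \emph{cross} if their geometric intersection number is positive. A curve \emph{misses} a subsurface $W$ if it can be isotoped off $W$; otherwise it \emph{cuts} $W$. A curve crossing a component of $\bdy W$ cuts $W$. A \emph{multicurve} is a set, possibly empty, of distinct disjoint curves. Its \emph{pieces} are the components obtained by cutting along it.

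A planar surface $W$ with $b$ boundary components has \emph{complexity} $\xi(W) = b-3$. Its curve complex $\calC(W)$ has a simplex for each non-empty multicurve in $W$. When $\xi(W) = 1$ we measure distances in the Farey graph, as usual. The following combines results of Masur and Minsky, of Klarreich, and of Gabai.

\begin{fact}[\cite{MM1,Klarreich} and {\cite[Theorem~0.1]{Gabai}}]
\label{Fac:Gabai}
Suppose that $W$ is planar and $\xi(W) \geq 2$. Then $\calC(W)$ is hyperbolic and its Gromov boundary is $(\xi(W)-2)$--connected.
\end{fact}

We write $\pi_W$ for subsurface projection to $\calC(W)$, when $\xi(W) \geq 1$. Curves that miss $W$ have empty projection. Disjoint curves that both cut $W$ have projections within a uniform distance~\cite[Lemma~2.3]{MM2}. Thus a curve in $W$ far from $\pi_W(a)$ crosses $a$. The same estimate, applied along paths, gives the following.

\begin{lemma}
\label{Lem:Bounded}
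Suppose that $X$ is a graph of curves in which adjacent curves are disjoint. Suppose that $O$ is a finite set of vertices, and let $N_\rho$ be its closed $\rho$--neighbourhood, with $N_{-1} = \emptyset$. If $\rho \geq 0$ and every curve of $N_{\rho-1}$ cuts $W$, then $\pi_W(N_\rho)$ is bounded. \qed
\end{lemma}

\subsection{Disk graphs and simple systems}

We identify an essential disk in $V$ with its boundary curve. These are the vertices of the \emph{disk graph} $\calD = \calD(V)$. Distinct disks are adjacent when they are disjoint.

A \emph{system} is a non-empty multicurve of disks. It is \emph{simple} if its pieces are planar; equivalently, if it cuts $V$ into balls. Every curve in a piece of a simple system is again a disk. Let $\calK$ be the poset of simple systems, ordered by inclusion. A simple system has between $g$ and $3g-3$ disks. So $\calK$ has dimension $n+1$.

The \emph{dual graph} $\Gamma(\Sigma)$ of a simple system $\Sigma$ has a vertex for each piece and an edge for each disk. For $E \subset \Sigma$, the system $\Sigma - E$ is simple if and only if $E$ is a forest in $\Gamma(\Sigma)$. If $\Sigma$ has $v$ pieces then it has $v + g - 1$ disks. Thus
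\begin{equation}
\label{Eqn:Count}
(v-1) + \sum_W \xi(W) = n+1,
\end{equation}
where the sum is over the pieces.

Every disk is disjoint from a simple system with only one piece, and this piece has positive complexity. So every ball of radius two in $\calD$ is infinite.

The next lemma is the usual surgery argument~\cite{McCullough,HOP}, with attention paid to distances.

\begin{lemma}
\label{Lem:Balls}
Suppose that $z$ is a disk and $r \geq 1$. The simple systems contained in the $r$--ball about $z$ form a contractible subposet of $\calK$. Thus $\calK$ is uniformly $q$--connected for all $q$.
\end{lemma}

\begin{proof}
Fix a simple system $\Sigma_0$ containing $z$. Let $R$ be a finite subset of the ball, and let $\calK(R)$ be the poset of simple systems contained in $R$. It suffices to contract $\calK(R)$ inside the given subposet. We may enlarge $R$ so that it contains $\Sigma_0$, and so that each of its members is joined to $z$ by a path in $R$ of length at most $r$. Realise all curves as hyperbolic geodesics.

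A \emph{wave} for $x \in R$ is a subarc $\beta$ of a curve of $\Sigma_0$ that meets $x$ exactly in its endpoints and is homotopic in $V$, relative to its endpoints, into the disk $x$. The lifts of a disk to the universal cover of $V$ are dual to a tree, and a non-constant closed path in a tree backtracks. So if $x$ crosses $\Sigma_0$ then it has a wave. For the same reason, if $y \in R$ is disjoint from $x$ and meets a wave $\beta$ for $x$, then $\beta$ properly contains a wave for $y$.

Suppose that some member of $R$ crosses $\Sigma_0$. Among all waves for all members of $R$, choose one that is minimal under inclusion. Say it is a wave for $x$. Surgery along it gives disks $x'$ and $x''$ that cobound a pair of pants with $x$. Each meets $\Sigma_0$ fewer times than $x$ does. By minimality, both are disjoint from every member of $R$ that is disjoint from $x$. So $R' = (R - \{x\}) \cup \{x',x''\}$ again lies in the ball and has the required paths. For systems $\Sigma$ containing $x$ we have inclusions
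\[
\Sigma \;\subset\; \Sigma \cup \{x',x''\} \;\supset\; (\Sigma - \{x\}) \cup \{x',x''\}.
\]
The last system is simple because $x$ is not a loop in the dual graph of the middle one. Fixing all other systems, these inclusions homotope $\calK(R)$ into $\calK(R')$.

After finitely many steps no member of $R$ crosses $\Sigma_0$. Then $\Sigma \subset \Sigma \cup \Sigma_0 \supset \Sigma_0$ gives the contraction.
\end{proof}

\section{Generic curves}

To move away from a set $\calA$ of curves we add curves that cross as much of $\calA$ as they can. In this section we show that a planar surface has a highly connected supply of these.

\subsection{Cores}

Fix a set $\calA$ of curves in $S$. Fix also an essential subsurface $F \subset S$ with no annular components. We allow $F$ to be disconnected or equal to $S$. In this subsection all multicurves lie in $F$ and have no component in $\calA$. Pieces are taken in $F$.

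\begin{definition}
A curve in a piece $W$ of a multicurve $\tau$ is \emph{generic over $\tau$} if it crosses every member of $\calA$ that cuts $W$. A component $x$ of $\tau$ is \emph{exposed} if some member of $\calA$ is disjoint from $x$ but cuts a piece adjacent to $x$. The \emph{core} $\nu(\tau)$ is the set of exposed components.
\end{definition}

A generic curve does not lie in $\calA$, since it does not cross itself.

\begin{lemma}
\label{Lem:Core}
Suppose that $\nu$ is the core of some multicurve.
\begin{enumerate}
\item The multicurves with core $\nu$ are exactly the multicurves $\nu \cup \tau'$ where every component of $\tau'$ is generic over $\nu$. A curve in a piece of $\nu \cup \tau'$ is generic over $\nu \cup \tau'$ if and only if it is generic over $\nu$.
\item There is a function $\Phi$ on multicurves, taking integer values in $[0,C]$, with the following property. Deleting an exposed component lowers $\Phi$. Deleting any other component leaves $\Phi$ unchanged.
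\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\tau$ has core $\nu$, and that $x \in \tau - \nu$ lies in the piece $W$ of $\nu$. Suppose that $a \in \calA$ is disjoint from $x$. Then $a$ misses the pieces of $\tau$ adjacent to $x$, and so is disjoint from their boundaries. Continuing across unexposed components, we find that $a$ misses every piece of $\tau$ inside $W$. Since $a \notin \tau$, it misses $W$. So $x$ is generic over $\nu$.

Conversely, suppose that the components of $\tau'$ are generic over $\nu$. Then $a \in \calA$ cuts a piece of $\nu \cup \tau'$ if and only if it cuts the piece of $\nu$ containing it. This proves the claim about genericity. It also shows that the exposed components of $\nu \cup \tau'$ are the exposed components of $\nu$. Taking $\tau' = \tau - \nu$ shows that these make up all of $\nu$. This proves (1).

For $a \in \calA$, let $U_a(\tau)$ be the union of the pieces of $\tau$ missed by $a$ and the annular neighbourhoods of the components of $\tau$ disjoint from $a$. Let $\mathcal{M}(\tau)$ be the set of subsurfaces occurring as a component of some $U_a(\tau)$. Its size is less than an integer $M$ depending only on $g$. Define
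\[
\Phi(\tau) = \sum_{U \in \mathcal{M}(\tau)} M^{|\chi(U)|}.
\]
Delete a component $x$. This changes $U_a$ only if $a$ is disjoint from $x$ and cuts an adjacent piece. So if $x$ is not exposed, then $\Phi$ is unchanged. If $x$ is exposed, then at least one member of $\mathcal{M}(\tau)$ has a boundary component parallel to $x$. All such members disappear. An annulus leaves nothing behind. Any other such member $U$ loses the piece adjacent to $x$, leaving subsurfaces with $|\chi| < |\chi(U)|$. There are no other new members. By the choice of $M$, the value of $\Phi$ drops.
\end{proof}

The next lemma turns this structure into a deformation. It is a form of the standard ``bad simplex'' argument.

\begin{lemma}
\label{Lem:Attach}
Suppose that $\calU$ is a simplicial complex and $N$ is an integer. Suppose that each simplex $\tau$, including the empty one, has a distinguished face $\nu(\tau)$ and an integer $\Phi(\tau) \in [0,C]$, so that the following hold.
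\begin{itemize}
\item For each distinguished face $\nu$ there is a complex $\calG_\nu$ so that the simplices $\tau$ with $\nu(\tau) = \nu$ are exactly the joins of $\nu$ with a (possibly empty) simplex of $\calG_\nu$.
\item Deleting a vertex of $\tau$ lowers $\Phi$ if the vertex lies in $\nu(\tau)$, and otherwise leaves $\Phi$ unchanged.
\item If $\nu \neq \emptyset$ then $\calG_\nu$ is $(N - |\nu| - 2)$--connected.
\end{itemize}
Then $(\calU,\calG_\emptyset)$ is $(N-2)$--connected. Also, for $k \leq N-2$, any map $S^k \to \calU$ can be homotoped into $\calG_\emptyset$ along tracks of diameter at most $C$ in the one-skeleton of $\calU$.
\end{lemma}

\begin{proof}
Filter $\calU$ by the subcomplexes where $\Phi \leq p$. The first of these is $\calG_\emptyset$. Each later one is obtained from its predecessor by attaching, independently, the joins $\nu * \calG_\nu$ with $\Phi(\nu) = p$ along $\bdy\nu * \calG_\nu$. The complex $\nu * \calG_\nu$ is contractible and has diameter at most two. The complex $\bdy\nu * \calG_\nu$ is $(N-3)$--connected. So this pair is $(N-2)$--connected. We now push simplices out of these joins, one value of $p$ at a time.
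\end{proof}

\subsection{Planar surfaces}

Suppose that $W \subset S$ is an essential planar subsurface, not an annulus. Suppose that $P$ is a set of at least two components of $\bdy W$. Let $\calC(W,P)$ be the subcomplex of $\calC(W)$ spanned by the curves having members of $P$ on both sides.

Suppose that $\nu$ is a simplex of $\calC(W,P)$ and $W'$ is one of its pieces. Let $P'$ be the set of components of $\bdy W'$ coming from $P$ or from $\nu$. Then $|P'| \geq 2$. A curve in $W'$ lies in $\calC(W,P)$ if and only if it lies in $\calC(W',P')$. The complexities of the pieces sum to $\xi(W) - |\nu|$.

\begin{definition}
Let $\calG(W,P;\calA)$ be the subcomplex of $\calC(W,P)$ spanned by the curves that cross every member of $\calA$ cutting $W$. We call $\calA$ \emph{tame} on $W$ if the following holds. Suppose that $\mu$ is a multicurve in $W$, possibly empty, each of whose components crosses every member of $\calA$ cutting $W$. Then $\pi_{W'}(\calA)$ is bounded for each piece $W'$ of $\mu$ of positive complexity.
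\end{definition}

\begin{proposition}
\label{Prop:Planar}
If $\calA$ is tame on $W$ then $\calG(W,P;\calA)$ is $(\xi(W)-2)$--connected.
\end{proposition}

\begin{proof}
We induct on $\xi = \xi(W)$. There is nothing to prove if $\xi = 0$. If $\xi \geq 1$ then the vertices of $\calC(W,P)$ are coarsely dense in $\calC(W)$, as they are preserved by the pure mapping class group. Those far from the bounded set $\pi_W(\calA)$ lie in $\calG = \calG(W,P;\calA)$. So $\calG$ is non-empty, and we may assume that $\xi \geq 2$. We measure distances in $\calC(W)$.

\medskip
\noindent\emph{Step 1: $\calC(W,P)$ is uniformly $(\xi-2)$--connected.}

Suppose first that $P = \{p,q\}$. We regard boundary components as punctures. A point of the Teichm\"uller space $\calT$ of $W$ is then a marked Riemann sphere punctured at $p = 0$, at $q = \infty$, and at points $z_0,\ldots,z_\xi$, up to multiplication by a scalar.

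Round circles meet at most twice. So the essential round circles of a point of $\calT$ form a set of uniformly bounded diameter in $\calC(W)$. One of them has uniformly bounded extremal length. To see this, apply a M\"obius map that puts one puncture at $\infty$ and a closest pair of the others at $0$ and $1$. Then the annulus $1/2 < |z - 1/2| < \sqrt{3}/2$ contains no puncture. Thus taking round circles agrees, up to bounded error, with the map $\calT \to \calC(W)$ of Masur and Minsky. That map is coarsely Lipschitz and sends Teichm\"uller geodesics to uniform unparametrised quasi-geodesics~\cite[Theorems~2.3 and~2.6]{MM1}.

The locus $|z_0| = \cdots = |z_\xi|$ is a closed submanifold of $\calT$ of codimension $\xi$. Let $\calT'$ be its complement. At a point of $\calT'$ the essential circles centred at $0$ form a simplex of $\calC(W,P)$. We weight each in proportion to the corresponding gap among the numbers $\log|z_i|$. This gives a continuous map $\lambda \from \calT' \to \calC(W,P)$.

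For a simplex $\sigma$, let $\calT_\sigma$ be the set of points whose circles include $\sigma$. Such a point is determined by the marked configurations in the pieces of $\sigma$, each up to a scalar, together with a gap and a real twist angle for each curve of $\sigma$. So $\calT_\sigma$ is a bundle with fibre $(\RR_{>0} \times \RR)^{|\sigma|}$ over a product of Teichm\"uller spaces. Thus it is contractible. Hence there is a map $s \from \calC(W,P) \to \calT'$ sending each barycentric simplex $\sigma_0 \subset \cdots \subset \sigma_i$ into $\calT_{\sigma_0}$. Both $\lambda \circ s$ and the identity send this simplex into the closed star of $\sigma_0$. So they are homotopic along tracks of bounded diameter.

Now take $f \from S^k \to \calC(W,P)$, where $k \leq \xi - 2$, with image of diameter at most $r$. Cone $s \circ f$ to one of its points along Teichm\"uller geodesics. The resulting ball has image of diameter at most $r + C$ in $\calC(W)$. Its dimension is less than $\xi$, so a small perturbation relative to its boundary moves it into $\calT'$. Applying $\lambda$ gives the desired filling.

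For general $P$, pick $p,q \in P$. A curve not separating $p$ from $q$ cuts off a subsurface containing neither. For a simplex $\tau$ of $\calC(W,P)$, let $U_1,\ldots,U_l$ be the maximal subsurfaces cut off in this way by its components. Let $\nu(\tau)$ be the set of curves cutting them off, let $W_0$ be the remaining piece of $\nu(\tau)$, and let $\Phi(\tau) = \sum |\chi(U_i)|$. Then $\calG_\nu$ is the join of $\calC(W_0,\{p,q\})$ and the complexes $\calC(U_i,P')$. When $\nu \neq \emptyset$ this is $(\xi - |\nu| - 2)$--connected, by induction with $\calA = \emptyset$. So Lemma~\ref{Lem:Attach} moves spheres of dimension at most $\xi-2$ a bounded distance into $\calC(W,\{p,q\})$. This completes Step~1.

\medskip
\noindent\emph{Step 2: pushing outwards.}

Take $f_0 \from S^k \to \calG$, where $k \leq \xi-2$. Choose as base vertex a curve $o$ in $W$ outside a finite subcomplex containing the image. Let $B_j$ be the $j$--ball about $o$ in $\calC(W)$. Let $\calZ_j \subset \calG$ be spanned by the vertices outside $B_j$. So $f_0$ lands in $\calZ_0$.

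Fix $j$. We apply Lemma~\ref{Lem:Core} with $F = W$ and with the set $\calA' = \calA \cup B_j$. Suppose that $\nu$ is the core of a simplex of $\calZ_j$. Every member of $\calA$ cutting $W$ cuts every piece of $\nu$. So a vertex of $\calC(W,P)$ that is generic over $\nu$, with respect to $\calA'$, lies in $\calZ_j$. Thus the first two hypotheses of Lemma~\ref{Lem:Attach} hold for $\calZ_j$. Here $\calG_\nu$ is the join of the complexes $\calG(W',P';\calA')$ over the pieces $W'$ of $\nu$. In particular $\calG_\emptyset = \calZ_{j+1}$.

Suppose that $\nu \neq \emptyset$. We claim that $\calA'$ is tame on each piece $W'$. Let $\mu \subset W'$ be as in the definition, and let $W''$ be a piece of $\mu$. Every component of $\nu \cup \mu$ crosses every member of $\calA$ cutting $W$. So $\pi_{W''}(\calA)$ is bounded. Also, every component of $\nu \cup \mu$ lies outside $B_j$, and so crosses all of $B_{j-1}$. Thus all of $B_{j-1}$ cuts $W''$, and $\pi_{W''}(B_j)$ is bounded by Lemma~\ref{Lem:Bounded}. This proves the claim. By induction $\calG_\nu$ is $(\xi-|\nu|-2)$--connected.

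Lemma~\ref{Lem:Attach} now gives maps $f_j \from S^k \to \calZ_j$, each homotopic in $\calG$ to the next, with $d(f_j,f_{j+1}) \leq C$.

\medskip
\noindent\emph{Step 3: filling.}

By Lemma~\ref{Lem:Limit} the $f_j$ converge to a map $f \from S^k \to \bdy\calC(W)$. By Fact~\ref{Fac:Gabai} this extends over $B^{k+1}$; we call the extension $f$ as well. Fix a large $t$. For $j$ large, $\gamma_t \circ f_j$ is within $C$ of $\gamma_t \circ f$ on $S^k$. Attach a collar to $B^{k+1}$. On the ball use $\gamma_t \circ f$. On the collar run along geodesics from $\gamma_t(f_j(u))$ out to $f_j(u)$. This is a $C$--continuous extension of $f_j$ that stays at distance at least $t-1$ from $o$.

By Step~1 and Lemma~\ref{Lem:Extend}, the map $f_j$ bounds a ball in $\calC(W,P)$ lying outside $B_{t-C}$. Since $\pi_W(\calA)$ is bounded, this ball lies in $\calG$ once $t$ is large. So $f_0$ is null-homotopic in $\calG$.
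\end{proof}

\section{Pushing disk systems}

Fix a finite non-empty set $O$ of disks. For $\rho \geq 0$ let $N_\rho$ be its closed $\rho$--neighbourhood in $\calD$. Let $\calK_\rho \subset \calK$ be the poset of simple systems having no disk in $N_\rho$. In this section we fix $\rho$ and take $\calA = N_\rho$. Our goal is the following.

\begin{proposition}
\label{Prop:Push}
Suppose that $(Y,Y_0)$ is a compact polyhedral pair of dimension at most $n$. Then every map $(Y,Y_0) \to (\calK_\rho,\calK_{\rho+1})$ is homotopic in $\calK_\rho$, relative to $Y_0$, to a map into $\calK_{\rho+1}$. The tracks of the homotopy have diameter at most $C$, independently of $O$ and $\rho$.
\end{proposition}

\subsection{Saturated sets}

\begin{definition}
A subposet $\calL \subset \calK_\rho$ is \emph{saturated} if, for every $\Sigma \in \calL$, it contains all simple subsystems of $\Sigma$ and all systems $\Sigma \cup \{x\}$ with $x$ generic over $\Sigma$.
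\end{definition}

\begin{lemma}
\label{Lem:UpLink}
Suppose that $\calL$ is saturated and $\Sigma \in \calL$. For each piece $W$ of $\Sigma$ choose a set $P_W$ of at least two components of $\bdy W$. Let $\calU$ be the subcomplex of the join of the $\calC(W,P_W)$ consisting of the simplices $\tau$ with $\Sigma \cup \tau \in \calL$. Then $\calU$ is $(N-2)$--connected, where $N = \sum_W \xi(W)$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{Lem:Core}, taking $F$ to be the union of the pieces of $\Sigma$. Since $\calL$ is saturated, the first two hypotheses of Lemma~\ref{Lem:Attach} hold for $\calU$. Here $\calG_\nu$ is the join of the complexes $\calG(W',P';\calA)$ over the pieces $W'$ of $\Sigma \cup \nu$.

The set $\calA$ is tame on each $W'$. This is because any piece appearing in the definition of tameness is bounded by disks outside $N_\rho$. These cross all of $N_{\rho-1}$, so Lemma~\ref{Lem:Bounded} applies. By Proposition~\ref{Prop:Planar}, the complex $\calG_\nu$ is $(N - |\nu| - 2)$--connected for every core $\nu$, including the empty one. Lemma~\ref{Lem:Attach} finishes the proof.
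\end{proof}

\subsection{Removing one disk}

For a disk $c$ and a saturated set $\calL$ we define
\begin{align*}
\operatorname{st}_\calL(c) &= \{ \Sigma \in \calL \mid \mbox{no disk of $\Sigma$ crosses $c$} \}, \\
\operatorname{lk}_\calL(c) &= \{ \Sigma \in \operatorname{st}_\calL(c) \mid c \notin \Sigma \}.
\end{align*}

\begin{proposition}
\label{Prop:Remove}
The pair $(\operatorname{st}_\calL(c), \operatorname{lk}_\calL(c))$ is $n$--connected.
\end{proposition}

\begin{proof}
We build $\operatorname{st}_\calL(c)$ from $\operatorname{lk}_\calL(c)$ by adding the systems of $\calL$ that contain $c$, in finitely many stages. Two systems added at the same stage will be incomparable. So it suffices to show that the \emph{descending link} of each system $\Sigma$ is $(n-1)$--connected. This is the join of two posets: the \emph{down-link}, of subsystems of $\Sigma$ already present, and the \emph{up-link}, of systems containing $\Sigma$ already present. We identify a subsystem $\Sigma - E$ with the non-empty forest $E \subset \Gamma(\Sigma)$.

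We first add the systems where $c$ is not a loop of the dual graph, in order of increasing number of disks. The down-link of such a system consists of the non-empty forests $E$ so that $E \cup \{c\}$ is a forest. The inclusions $E \subset E \cup \{c\} \supset \{c\}$ contract it. So the descending link is contractible.

Now suppose that $c$ is a loop of $\Gamma(\Sigma)$. We call its vertex the \emph{root}. \emph{Layer $i$} consists of the vertices at distance $i$ from the root. Let $v_i$ be the number of pieces in layer $i$, and let $w_i$ be the sum of $|\chi|$ over these pieces. Define
\[
h(\Sigma) = (w_0, v_1, w_1, v_2, w_2, \ldots).
\]
This takes finitely many values. We add these systems in \emph{decreasing} lexicographic order of $h$. The computations below show that comparable systems have different values of $h$.

For a piece $W$ in layer $i \geq 1$, let $P_W$ be the non-empty set of edges joining it to layer $i-1$. We regard these also as components of $\bdy W$. For the root, let $P_W$ consist of the two sides of $c$.

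\medskip
\noindent\emph{The down-link.}
Let $E$ be a non-empty forest, and let $i$ be the lowest layer it touches. Collapsing $E$ does not change the layers below $i$. The new layer $i$ is the image of the old one. If $E$ connects two vertices of layer $i$, then $v_i$ decreases, so $\Sigma - E$ is not yet present. Otherwise $v_i$ is unchanged and $w_i$ increases, so $\Sigma - E$ is present.

Let $J$ be the join of the discrete sets $P_W$, taken over all pieces other than the root. A simplex of $J$ is a forest. Each of its components has exactly one vertex from which it does not descend to a lower layer. So it lies in the down-link.

Conversely, suppose that $E$ lies in the down-link and has lowest layer $i$. Then $E$ contains an edge from some $W$ in layer $i+1$ to layer $i$. It contains no other member of $P_W$. The simplices of $J$ contained in $E$ form the join of the sets $E \cap P_{W'}$. Since one of these sets is a single point, this join is contractible. By Quillen's fibre lemma~\cite[Proposition~1.6]{Quillen} the down-link is homotopy equivalent to $J$.

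If some $P_W$ is a single point then $J$ is contractible, and we are done. So we assume that $|P_W| \geq 2$ for all $W$. The complex $J$ is $(v-3)$--connected, where $v$ is the number of pieces of $\Sigma$.

\medskip
\noindent\emph{The up-link.}
Suppose that $\Sigma \cup \tau \in \calL$, where $\tau$ is non-empty and has no component in $\Sigma$. Let $i$ be the lowest layer containing a curve of $\tau$.

Suppose that some curve of $\tau$, in a piece $W$ of layer $i$, lies in $\calC(W,P_W)$. If $i = 0$ then $c$ is not a loop for $\Sigma \cup \tau$. If $i \geq 1$ then the lower layers are unchanged and $v_i$ increases. In either case $\Sigma \cup \tau$ is present. If there is no such curve then the lower layers and $v_i$ are unchanged, while $w_i$ decreases. So $\Sigma \cup \tau$ is not yet present.

Thus the up-link contains all simplices of the complex $\calU$ of Lemma~\ref{Lem:UpLink}. Discarding the curves that lie in no $\calC(W,P_W)$ is a deformation retraction of the up-link onto $\calU$. So the up-link is $(N-2)$--connected, where $N = \sum_W \xi(W)$.

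\medskip
The descending link is therefore $((v-1) + N - 2)$--connected. By~\eqref{Eqn:Count} this number is $n-1$.
\end{proof}

\subsection{Removing all nearest disks}

\begin{proof}[Proof of Proposition~\ref{Prop:Push}]
We apply Lemma~\ref{Lem:Core} with $F = S$. A system of $\calK_\rho$ has empty core exactly when all of its disks cross all of $N_\rho$; that is, exactly when it lies in $\calK_{\rho+1}$. These are also the systems with $\Phi = 0$. Let $\calL_p$ be the set of systems of $\calK_\rho$ with $\Phi \leq p$. Since $\Phi \leq C$, it suffices to push our map from $\calL_p$ into $\calL_{p-1}$, for $p \geq 1$, along tracks of bounded diameter.

For each core $\nu$ with $\Phi(\nu) = p$, let $Q_\nu$ be the set of systems of $\calK_\rho$ with core $\nu$. Comparable systems with equal $\Phi$ have equal cores. So a simplex of $\calL_p$ meets at most one $Q_\nu$. By Lemma~\ref{Lem:Core}, both $\calL = \calL_{p-1} \cup Q_\nu$ and $\calL' = \calL_{p-1}$ are saturated. Choose $c \in \nu$. Every system in $Q_\nu$ contains $c$. So every simplex of $\calL_p$ meeting $Q_\nu$ lies in $\operatorname{st}_\calL(c)$. Also
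\[
\operatorname{lk}_\calL(c) = \operatorname{lk}_{\calL'}(c) \;\subset\; \operatorname{st}_{\calL'}(c) \;\subset\; \operatorname{st}_\calL(c).
\]
By Proposition~\ref{Prop:Remove}, each star is $n$--connected relative to the common link. Thus the pair $(\operatorname{st}_\calL(c), \operatorname{st}_{\calL'}(c))$ is $n$--connected.

Make the map simplicial. Working up through the skeleta of $Y$, push each simplex meeting $Q_\nu$ into $\calL_{p-1}$, staying inside the corresponding $\operatorname{st}_\calL(c)$. This star has diameter at most two in $\calD$.
\end{proof}

\section{The boundary of the disk graph}

We now verify the hypotheses of Fact~\ref{Fac:Nobeling} for $Z = \bdy\calD$. Fix a base disk $o$. By Lemma~\ref{Lem:Balls}, we may apply Lemma~\ref{Lem:Extend} to $\calK$ in any fixed dimension.

\subsection{Connectivity}

\begin{lemma}
\label{Lem:Escape}
Suppose that $Y$ is a compact polyhedron of dimension at most $n$, that $f_0 \from Y \to \calK$ is continuous, and that $O$ is a finite non-empty set of disks. Then there is a continuous map $f \from Y \to Z$ so that, for all $z \in O$ and $u \in Y$,
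\[
(f_0(u)|f(u))_z \geq d(z,f_0(u))/C - C.
\]
\end{lemma}

\begin{proof}
Only finitely many disks appear in the image of $f_0$. Replace each member of $O$ by a disk within distance two that does not appear. With respect to this new set, $f_0$ lands in $\calK_0$. Proposition~\ref{Prop:Push} gives maps $f_j \from Y \to \calK_j$ with $d(f_j,f_{j+1}) \leq C$. Now apply Lemma~\ref{Lem:Limit} to each $z \in O$.
\end{proof}

\begin{proposition}
\label{Prop:Connected}
The space $Z$ is non-empty, $(n-1)$--connected, and locally $k$--connected for all $k < n$.
\end{proposition}

\begin{proof}
It is non-empty by Lemma~\ref{Lem:Escape}. Take $h \from S^k \to Z$, where $k < n$, and fix a large $T$. By Lemma~\ref{Lem:Extend} there are maps $a_j \from S^k \to \calK$ within $C$ of $\gamma_{T+j} \circ h$. There are also homotopies from $a_j$ to $a_{j+1}$ that stay within $C$ of $\gamma_{T+j} \circ h$. Extend $a_0$ to $f_0 \from B^{k+1} \to \calK$. Choose a disk $o'$ within distance two of $o$ that does not appear in the image of $f_0$. Take $O = \{o'\}$. So $f_0$ lands in $\calK_0$. Since $T$ is large, the homotopy from $a_j$ to $a_{j+1}$ lies in $\calK_{j+1}$.

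Suppose that $f_j \from B^{k+1} \to \calK_j$ extends $a_j$. Insert the homotopy from $a_j$ to $a_{j+1}$ in a thin collar of the boundary. Then apply Proposition~\ref{Prop:Push} relative to the boundary. This gives $f_{j+1} \from B^{k+1} \to \calK_{j+1}$, extending $a_{j+1}$ and within $C$ of $f_j$. By Lemma~\ref{Lem:Limit} the $f_j$ converge to a continuous map $f \from B^{k+1} \to Z$. It extends $h$.

Finally, suppose that $\zeta \in Z$ and $(h(u)|\zeta)_o \geq T$ for all $u$. Then $a_0$ lies within $C$ of $\gamma_T(\zeta)$. By Lemma~\ref{Lem:Balls} we may choose $f_0$ to do the same. Lemma~\ref{Lem:Limit} then gives $(f(u)|\zeta)_o \geq T/C - C$ for all $u$. So small spheres near $\zeta$ bound small balls.
\end{proof}

\subsection{Locally finite disks}

\begin{proposition}
\label{Prop:Disks}
The space $Z$ has the locally finite $n$--disks property.
\end{proposition}

\begin{proof}
Fix an open cover of $Z$ and maps $h_i \from B^n \to Z$. Choose a $1$--Lipschitz function $\eta \from Z \to (0,1]$ so that the ball of radius $\eta(y)$ about $y$ always lies in a member of the cover. Put $t(y) = \Lambda/\eta(y)$, where $\Lambda$ is large. No constant $C$ below depends on $\Lambda$.

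By Lemma~\ref{Lem:Extend} there is a map $f_i \from B^n \to \calK$ with $f_i(u)$ within $C$ of $\gamma_{2t(y)}(y)$, where $y = h_i(u)$. Enumerate the disks of $V$. Let $O_i$ be a finite set containing the first $i$ disks, and also containing a disk within $C$ of $\gamma_{t(y)}(y)$ for each $y$ in the compact set $h_i(B^n)$. Lemma~\ref{Lem:Escape}, applied to $f_i$ and $O_i$, gives a map $h_i' \from B^n \to Z$.

Fix $i$ and $u$. Write $y = h_i(u)$, $x = f_i(u)$, and $y' = h_i'(u)$. Take $z \in O_i$ within $C$ of $\gamma_{t(y)}(y)$. Then $(x|y')_z \geq \Lambda/C - C$, while $(o|x)_z \leq C$. Since $\Lambda$ is large, hyperbolicity gives $(o|y')_z \leq C$. It follows that $(y|y')_o \geq t(y) - C$. Again since $\Lambda$ is large,
\[
\varrho(y,y') \leq \eta(y)/2.
\]
So $y$ and $y'$ lie in a common member of the cover.

Now fix $\zeta \in Z$. Suppose that $\varrho(y',\zeta) \leq \eta(\zeta)/2$. Then $\eta(y) \geq \eta(\zeta)/3$. So $d(o,x) \leq T_0$, where $T_0$ depends on $\zeta$ but not on $i$ or $u$. Fix $T$ much larger than $T_0$, and now let $z = \gamma_T(\zeta)$. For all large $i$ we have $z \in O_i$. Then both $(x|y')_z$ and $(x|o)_z$ are at least $(T - T_0)/C - C$. Hence so is $(o|y')_z$. On the other hand, if $(y'|\zeta)_o \geq T$ then $(o|y')_z \leq C$. By the choice of $T$ this is impossible. So a fixed neighbourhood of $\zeta$ misses $h_i'(B^n)$ for all large $i$.
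\end{proof}

\subsection{Dimension}

\begin{proposition}
\label{Prop:Dimension}
We have $\dim Z \leq n$.
\end{proposition}

\begin{proof}
By Fact~\ref{Fac:Morita} it suffices to prove that $\dim(Z \times [0,1]) \leq n+1$. Fix an open cover of $Z \times [0,1]$. Since the interval is compact, there is a $1$--Lipschitz function $\eta \from Z \to (0,1]$ so that, for all $(y,s)$, the ball of radius $\eta(y)$ about $(y,s)$ in the maximum metric lies in a member of the cover. Put $t(y) = \Lambda/\eta(y)$, where $\Lambda$ is large. Define
\[
\phi(y,s) = \gamma_{(1+s)t(y)}(y).
\]
This is $C$--continuous, independently of $\eta$ and $\Lambda$.

The graph $\calD$ has finite asymptotic dimension~\cite{FS,Ham2}. So it has a cover of finite multiplicity, by uniformly bounded sets, so that every set of diameter at most $C$ lies in a member. The interiors of the preimages under $\phi$ form an open cover of $Z \times [0,1]$. A partition of unity gives a map to the nerve, which is finite-dimensional. We map the nerve to $\calK$ one skeleton at a time, using Lemma~\ref{Lem:Balls}. The composition is a continuous map $f \from Z \times [0,1] \to \calK$ within $C$ of $\phi$.

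The preimages of the open stars of the vertices of $\calK$ form an open cover of multiplicity at most $n+2$. We show that it refines the given cover. Suppose that $(y,s)$ and $(y',s')$ lie in one of these preimages. Then $d(\phi(y,s),\phi(y',s')) \leq C$. So
\[
(y|y')_o \geq t(y) - C \quad \mbox{and} \quad |(1+s)t(y) - (1+s')t(y')| \leq C.
\]
For $\Lambda$ large, the first inequality gives $\varrho(y,y') \leq \eta(y)^2/2\Lambda$. As $\eta$ is $1$--Lipschitz, it follows that $|t(y) - t(y')| \leq 1$. The second inequality then gives $|s-s'| \leq C\eta(y)/\Lambda < \eta(y)$. So the preimage lies in the ball of radius $\eta(y)$ about $(y,s)$.
\end{proof}

Propositions~\ref{Prop:Connected}, \ref{Prop:Disks}, and~\ref{Prop:Dimension}, together with Fact~\ref{Fac:Nobeling}, give our main result.

\begin{theorem}
\label{Thm:Main}
Suppose that $V$ is a handlebody of genus $g \geq 2$. Then $\bdy\calD(V)$ is homeomorphic to the N\"obeling space of dimension $2g-4$. \qed
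\end{theorem}

\begin{corollary}
\label{Cor:Bound}
Suppose that $V$ is a handlebody of genus $g\geq 2$. Then
\[
\asydim \calD(V) \geq 2g-3.
\]
Also, handlebodies of different genera, both at least two, have disk graphs that are not quasi-isometric.
\end{corollary}

\begin{proof}
A quasi-isometry of hyperbolic graphs induces a homeomorphism of their boundaries. So the second statement follows from Theorem~\ref{Thm:Main}.

For the first, suppose that $\asydim \calD \leq n$. Then $\calD$ has a cover of multiplicity at most $n+1$, by uniformly bounded sets, so that every set of diameter at most $C$ lies in a member. Fix an $n$--cube $Q \subset Z$. The function $(y,s) \mapsto \gamma_s(y)$ is $C$--continuous on the $(n+1)$--cube $Q \times [t,2t]$. So the interiors of the preimages form an open cover of this cube, of multiplicity at most $n+1$. When $t$ is large, no member meets two opposite faces. This contradicts Lebesgue's covering theorem.
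\end{proof}

\end{document}
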